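# On the families of finite groups acting on a compact manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize, in terms of chain complexes of projective modules, the families of finite groups which act smoothly and faithfully on a single compact manifold, provided that each prime divides the order of only finitely many members. As an application, we prove that there is a compact manifold on which all groups of order $p^r$ act, for all primes $p$, if and only if $r\le 5$.

## 1. Introduction

Let $\mathcal F$ be a family of finite groups, considered up to isomorphism. We call $\mathcal F$ *realizable* if there is one compact smooth manifold on which every member of $\mathcal F$ acts smoothly and faithfully. Finite families are realizable, because every finite group acts freely on some $SU(n)$. Infinite families are strongly restricted. The elementary abelian groups acting on a compact manifold have bounded rank (Mann and Su [8]). The finite groups acting on it have nilpotent subgroups of bounded index (Csikós, Pyber and E. Szabó [3], proving the revised conjecture of Ghys).

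D. R. Szabó [12, Question 1.1] asked which families are realizable. A natural test case is the family $\mathcal P_r$ of all groups of order $p^r$, where $r$ is fixed and $p$ runs over the primes. Neither of the above restrictions excludes it.

The known constructions concern groups of nilpotency class two. Infinitely many finite Heisenberg groups act on $T^2\times S^2$ [2], and Mundet i Riera [9] found analogous actions in higher rank. D. R. Szabó realized the special $p$-groups in $\mathcal P_r$ [12] and then, answering a question of Mundet i Riera, all groups of class at most two and bounded rank [13]. In particular $\mathcal P_3$ is realizable. In the opposite direction, [3, Question 1.5] asks whether the finite groups acting smoothly on a compact manifold always have subgroups of class at most two and bounded index. This holds for closed manifolds of dimension at most four [10].

We call a family *thin* if each prime divides the order of only finitely many of its members. The families $\mathcal P_r$ are thin. Our results are the following (see Theorems 3.2, 4.5 and 5.3).

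**(a)** A thin family is realizable if and only if each member $G$ has a complex
$$0\to C_c\to\cdots\to C_0\to 0$$
of finitely generated projective $\mathbb ZG$-modules with $H_0(C)=\mathbb Z$, where $c$ does not depend on $G$ and the graded abelian groups $H_*(C)$ fall into finitely many isomorphism classes. In that case all members act freely on one closed simply connected manifold.

**(b)** The family $\mathcal P_r$ is realizable if and only if $r\le5$.

Thus (a) answers Szabó's question for thin families. It is analogous to Swan's theorem [11], which passes from periodic resolutions to free actions on homotopy spheres. Since $\mathcal P_5$ contains groups of class four for every prime, (b) also gives a negative answer to the question in [3].

The main tools are Sullivan models, Wall's results on finiteness and on thickenings, and twisting cochains. We kill even-dimensional cohomology classes by fibrations whose fibres are rationally odd spheres. This device has been studied by J. Zhou in connection with a question of Gromov, and it has an algebraic counterpart in the complexes of Benson and Carlson [1]. Methods of rational homotopy theory were applied to free actions at large primes by Hanke [7].

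## 2. Odd towers and two technical results

This section contains the rational and the geometric ingredients used in §§3 and 4. Algebras are commutative differential graded algebras over $\mathbb Q$, for which we refer to [4].

An *extension* of an algebra is obtained by adjoining free generators of positive degree one after another, the differential of each lying in the preceding algebra. It is *odd* if all new generators have odd degree.

An *odd tower* is a finite composite of principal fibrations with fibres $K(\mathbb Z,2i-1)$, $i\ge1$. Its fibre is a connected space of finite type with finite-dimensional rational homology.

Suppose that a space $K$ of finite type maps to the rational space with model $\mathcal A$. A finite odd extension of $\mathcal A$ defines a tower of principal $K(\mathbb Q,2i-1)$-fibrations, which we pull back to $K$. Multiplying the successive classifying classes by non-zero integers gives an odd tower over $K$. We say that this tower *realizes* the extension.

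Below, $\mathbb C[u]$ has zero differential and $\deg u=2$.

**Lemma 2.1.** *Let $\mathcal A$ be an algebra of finite type with $\mathcal A^0=\mathbb Q$ and $\mathcal A^1=0$. There is an increasing sequence of finite odd extensions $\mathcal A_n$ of $\mathcal A$, with union $\mathcal A_\infty$, such that:*

1. *If $\mathcal A$ is a minimal Sullivan algebra with finitely many generators, then $H^*(\mathcal A_n)$ is finite-dimensional for large $n$.*
2. *For every morphism $f:\mathcal A_\infty\to\mathbb C[u]$ and every finite extension $\mathcal D$ of $\mathcal A$, not necessarily odd, the restriction $f|\mathcal A$ extends to $\mathcal D$.*

*Proof.* Put $\mathcal A_0=\mathcal A$. Obtain $\mathcal A_n$ by adjoining generators of degree $2n-1$ which kill a basis of $H^{2n}(\mathcal A_{n-1})$. By the Serre spectral sequence, $H^{2n}(\mathcal A_n)=0$ and the lower cohomology is unchanged.

Thus $\mathcal A_\infty$ models a simply connected space whose reduced rational homology lies in odd degrees. By Hilton's theorem, a wedge of odd spheres has no rational homotopy in even degrees. Induction over the cells then shows that our space is rationally such a wedge. Hence the minimal model $\mathcal M$ of $\mathcal A_\infty$ has only odd generators.

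(1) The generating space of the minimal model of a Sullivan algebra is the homology of the linear part of the differential [4, §14]. So every even generator of $\mathcal A$ is a boundary for the linear part of the differential of $\mathcal A_\infty$, and therefore of $\mathcal A_n$ for large $n$. The minimal model of such an $\mathcal A_n$ is an exterior algebra on finitely many generators.

(2) Write $\mathcal A_\infty\otimes_{\mathcal A}\mathcal D=\mathcal A_\infty\otimes\Lambda(e_1,\dots,e_r)$. After a change of the generators $e_i$, this extension is induced from an extension of $\mathcal M$. Indeed, assume this for $e_1,\dots,e_{i-1}$. Then
$$\mathcal M\otimes\Lambda(e_1,\dots,e_{i-1})\to\mathcal A_\infty\otimes\Lambda(e_1,\dots,e_{i-1})$$
is a quasi-isomorphism. We can therefore subtract an element of the target from $e_i$ so that $de_i$ becomes the image of a cocycle.

Since the generators of $\mathcal M$ are odd, $f$ vanishes on the image of $\mathcal M^{>0}$. We extend $f$ by sending all the new $e_i$ to zero. $\square$

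A complex of modules is *perfect* if it is quasi-isomorphic to a bounded complex of finitely generated projective modules. We write $\tau_{\le n}$ for the truncation which keeps the homology in degrees at most $n$.

**Lemma 2.2.** *Let $G$ be a finite group and $Y$ a free $G$-CW-complex with finite skeleta. Assume that $\tau_{\le n}C_*(Y;\mathbb Z_{(p)})$ is perfect over $\mathbb Z_{(p)}G$ for every prime $p$ dividing $|G|$.*

1. *There is a complex of finitely generated projective $\mathbb ZG$-modules in degrees $0,\dots,n+1$ whose homology is $H_{\le n}(Y;\mathbb Z)$.*
2. *Suppose that $n\ge2$ and that $Y$ is homotopy equivalent to a simply connected suspension $S$. Then $G$ acts freely and smoothly on a closed simply connected manifold which depends only on $S$ and $n$.*

*Proof.* (1) The truncation is represented by
$$0\to B_n\to C_n(Y)\to\cdots\to C_0(Y)\to0,\tag{2.1}$$
where $B_n$ is the module of boundaries. The lattice $B_n$ has finite projective dimension after localization at each prime dividing $|G|$. Hence it is projective.

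(2) The surjection
$$\pi_{n+1}(Y,Y^{(n)})=H_{n+1}(Y,Y^{(n)})\to B_n$$
splits. If $\Phi$ is a free module of countably infinite rank, then $B_n\oplus\Phi$ is free. Add to $Y^{(n)}$ free orbits of $n$-spheres corresponding to $\Phi$. Then use the splitting to attach $(n+1)$-cells along a basis of $B_n\oplus\Phi$.

This gives a simply connected free $G$-complex $X$ of dimension $n+1$, whose chain complex is equivalent to (2.1). It also gives a map $X\to Y$ which is an isomorphism on $H_{\le n}$. The quotient $X/G$ is finitely dominated [14], and the finiteness obstruction of $X/G\times S^3$ vanishes [5]. So $X/G\times S^3$ is homotopy equivalent to a finite complex of dimension at most $n+4$ [14].

Only finitely many homotopy types $X$ occur for given $S$ and $n$. Indeed, $H_*(X)$ is prescribed. The rational Hurewicz map of $X$ is onto, because this is true for $S$ and $X\to Y$ is $n$-connected. In a homology decomposition of $X$, the cells corresponding to the free part of the homology are therefore attached by elements of finite order. The maps from Moore spaces of finite groups also form finitely many homotopy classes. So there are finitely many possibilities at each stage.

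Embed the above finite complex in $\mathbb R^{2n+10}$, and let $V$ be the universal cover of a smooth regular neighbourhood. Then $V$ is a parallelizable thickening of $X\times S^3$. In this range of dimensions, thickenings are classified by their stable tangent bundles [15]. Hence there are finitely many possibilities for $V$ up to diffeomorphism.

The group $G$ acts freely on the closed simply connected manifold $\partial V$. The product of all possible manifolds $\partial V$ has the required property. $\square$

## 3. The homological criterion

In this section we pass from chain complexes to group actions. We do not realize the given complex. We construct a space whose homology depends only on the homology of that complex.

**Proposition 3.1.** *Let $c\ge0$ and let $H$ be a finitely generated graded abelian group with $H_0=\mathbb Z$. There are an integer $m\ge1$ and a closed simply connected manifold $M$ with the following property. Suppose that $G$ has order prime to $m$, and that $C$ is a complex of finitely generated projective $\mathbb ZG$-modules in degrees $0,\dots,c$ with $H_*(C)\cong H$ as abelian groups. Then $G$ acts freely and smoothly on $M$.*

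*Proof.* We enlarge $m$ several times, always independently of $G$.

Let $\mathcal K$ be the space of objects of the derived $\infty$-category $D(\mathbb Z)$ whose homology is isomorphic to $H$. It is connected, and
$$\pi_1\mathcal K=\operatorname{Aut}_{D(\mathbb Z)}(H),\qquad \pi_{i+1}\mathcal K=\operatorname{Hom}_{D(\mathbb Z)}(H[i],H)\quad(i\ge1).$$
The complex $C$ is classified by a map $BG\to\mathcal K$.

The group $\pi_1\mathcal K$ acts faithfully on the finitely generated abelian group $\operatorname{End}_{D(\mathbb Z)}(H)$. So only finitely many primes occur as orders of its elements, and we let them divide $m$. The classifying map then lifts to the universal cover $K$ of $\mathcal K$.

The minimal model of $K$ has finitely many generators. Lemma 2.1(1) gives an odd tower $W\to K$ and an integer $D$ such that $H^i(W;\mathbb Q)=0$ for $i>D$. Let $F$ be the fibre of this tower, and choose $d$ with $H_i(F;\mathbb Q)=0$ for $i>d$.

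Let $\mathcal C$ be the tautological local system of complexes on $K$. Its truncation $\mathcal C\to H_0(\mathcal C)=\mathbb Z$ fits into a cofibre sequence
$$\mathcal C\longrightarrow\mathbb Z\stackrel{\delta}{\longrightarrow}\mathcal L.$$
The homology of $\mathcal L^{\otimes e}$ lies in degrees between $2e$ and $e(c+1)$, and has trivial monodromy. Fix $e$ with $2e>D$. Then $H^0(W;\mathcal L^{\otimes e})$ is finite. After enlarging $m$ and extending scalars to $\Bbbk=\mathbb Z[1/m]$, we therefore have
$$\delta^{\otimes e}=0\quad\text{over }W.\tag{3.1}$$
Put $N=2d+e(c+1)+2$. Enlarge $m$ so that $H_i(F;\Bbbk)$ is free for $i\le N$. In particular this group vanishes for $d<i\le N$.

Let $E\to BG$ be the pullback of $W$, and let $Y\simeq F$ be the corresponding $G$-cover of $E$. Denote by $L$ the pullback of $\mathcal L\otimes\Bbbk$ to $BG$, and by $Q$ the fibre of $\delta^{\otimes e}:\Bbbk\to L^{\otimes e}$. The complex $Q$ is an iterated extension of the complexes $C\otimes L^{\otimes i}$, $0\le i<e$. So it is perfect over $\Bbbk G$. Its homology lies in degrees $0,\dots,e(c+1)-1$.

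By (3.1), the constant system $\Bbbk$ on $E$ is a retract of the pullback of $Q$. Taking chains along the fibres of $E\to BG$, we find that $C_*(Y;\Bbbk)$ is a retract of $C_*(Y;\Bbbk)\otimes Q$ in $D(\Bbbk G)$.

Put $P=\tau_{\le d}C_*(Y;\Bbbk)$. Applying $\tau_{\le N}$ to the retraction shows that $P$ is a retract of $P\otimes Q$. Since $Q$ is perfect, so is $P\otimes Q$, and hence so is $P$.

Finally, consider the join $Y*Y\simeq\Sigma(F\wedge F)$, replaced by a free $G$-CW-model with finite skeleta. The complex $\tau_{\le2d+2}C_*(Y*Y;\Bbbk)$ is the homotopy pushout of
$$P\longleftarrow P\otimes P\longrightarrow P,$$
and is therefore perfect. Lemma 2.2(2) completes the proof. $\square$

**Theorem 3.2.** *For a thin family $\mathcal F$, the following conditions are equivalent.*

1. *$\mathcal F$ is realizable.*
2. *All members of $\mathcal F$ act freely and smoothly on one closed simply connected manifold.*
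3. *There is an integer $c$ such that each $G\in\mathcal F$ has a complex $C$ of finitely generated projective $\mathbb ZG$-modules in degrees $0,\dots,c$ with $H_0(C)=\mathbb Z$, and the graded abelian groups $H_*(C)$ fall into finitely many isomorphism classes.*

*Proof.* Each condition is unaffected by adding finitely many groups, since these act freely on some $SU(n)$. As $\mathcal F$ is thin, we may thus assume that the orders of its members are prime to any fixed integer.

Assume (1). We may suppose that each $G$ preserves every component of the manifold and of its orthonormal frame bundle, formed with an invariant metric. Choose one component of the frame bundle over each component of the manifold, and take their product. This is a compact connected space whose homeomorphism type does not depend on $G$, and $G$ acts freely on it. Its equivariant cellular chains give (3).

Assume (3). Apply Proposition 3.1 to each of the finitely many groups $H_*(C)$, and take the product of the resulting manifolds. This gives (2), which implies (1). $\square$

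## 4. The groups of order at most $p^5$

We verify condition (3) by comparing these groups with two fixed spaces.

Let $T$ be the three-dimensional torus with character group $\mathbb Z[\nu]/(\nu^3)$. Let $\mathbb Z$ act on $T$ by $1+\nu$, and let $\mathbb Z^2$ act by $1+\nu$ and $1+\nu^2$. For $j=1,2$ put $X_j=B(T\rtimes\mathbb Z^j)$. Throughout this section,
$$(j,k)=(1,4)\quad\text{or}\quad(j,k)=(2,2).$$

The spaces $X_j$ are nilpotent. The logarithms of the two generators are $\nu-\nu^2/2$ and $\nu^2$. After a linear change of generators, the minimal model of $X_2$ is
$$\mathcal B_2=\Lambda(s,t)\otimes\mathbb Q[a,b,v],\qquad ds=dt=da=0,\quad db=sa,\quad dv=sb+ta,$$
with $s,t$ of degree one and $a,b,v$ of degree two. The minimal model of $X_1$ is $\mathcal B_1=\mathcal B_2/(t)$.

Our aim is an odd tower over $X_j$ which is trivial over the $k$-skeleton and whose total space has finite-dimensional rational cohomology. For $j=2$ we need an auxiliary generator $w$ of degree two, with $dw=sv+tb$. Put
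$$R=\mathbb Q[a,b,v,w],\qquad \mathfrak m=(a,b,v),$$
$$\theta=a\partial_b+b\partial_v+v\partial_w,\qquad \eta=a\partial_v+b\partial_w.$$
On $R$ we have $d=s\theta+t\eta$. The derivations $\theta$ and $\eta$ commute, are locally nilpotent, and preserve $\mathfrak m$. The next lemma is the reason for adding $w$.

**Lemma 4.1.** *Let $U$ be a finitely generated $R$-module, killed by a power of $(a,b)$. Suppose that $U$ carries a locally nilpotent operator $\theta$ satisfying the Leibniz rule. Then for every $n$ there is an $n'$ with $\mathfrak m^{n'}U\subset\theta(\mathfrak m^nU)$.*

*Proof.* On $R/(a,b)=\mathbb Q[v,w]$ we have $\theta=v\partial_w$. So the assertion holds for this module and for its quotients by $\theta$-stable submodules.

If $U\ne0$, the annihilator of $(a,b)$ in $U$ is non-zero and $\theta$-stable. It therefore contains a non-zero element killed by $\theta$. By Noetherian induction, $U$ has a finite filtration by $\theta$-stable submodules with quotients of the preceding kind.

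It remains to treat an extension $0\to U'\to U\to U''\to0$. Given $n$, use the assertion for $U'$ and $U''$ and the Artin–Rees lemma to choose $n\le n_1\le n_2\le n_3$ with
$$\mathfrak m^{n_1}U'\subset\theta(\mathfrak m^nU'),\qquad U'\cap\mathfrak m^{n_2}U\subset\mathfrak m^{n_1}U',\qquad \mathfrak m^{n_3}U''\subset\theta(\mathfrak m^{n_2}U'').$$
Then $n'=n_3$ works. $\square$

**Lemma 4.2.** *Let $\mathcal A=\mathbb Q\oplus\mathcal B_j^{>k}\subset\mathcal B_j$. There is a finite extension $\mathcal D$ of $\mathcal A$ such that every morphism $\mathcal B_j\otimes_{\mathcal A}\mathcal D\to\mathbb C[u]$ vanishes on $a,b,v$.*

*Proof.* Let first $j=2$. We adjoin $w$, and then odd generators $y_1,y_2,\dots$. At each stage we write $P=R\otimes\Lambda(y_1,\dots,y_l)$, and $P_i$ for its part of degree $i$ in the $y$'s. The differential of every new odd generator will have the form
$$f+sg_1+tg_2+st\,g_3,\qquad f\in\mathfrak m^2,\quad g_1,g_2\in\mathfrak mP_1,\quad g_3\in\mathfrak mP_2.\tag{4.1}$$
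In (4.1) and in $dw$, the coefficients of all monomials in $w$ and the $y$'s lie in $\mathcal B_2^{>2}$. So the resulting algebra is induced from an extension $\mathcal D$ of $\mathcal A$.

We begin with the cocycles
$$dy_1=a^2,\qquad dy_2=b^3-3abv+3a^2w.$$
At each stage the differential of $x\in P$ can be written as
$$dx=\partial x+s\,\theta x+t\,\eta x+st\,hx,$$
where $\partial$ is a Koszul differential. The derivations $\theta,\eta$ preserve each $P_i$, commute with $\partial$, and are locally nilpotent. The ideal $J=\partial P_1$ is stable under $\theta$ and $\eta$, and it contains a power of $(a,b)$. Since $J$ kills the Koszul homology, Lemma 4.1 applies to $H_1(P,\partial)$.

Suppose that $J$ contains no power of $\mathfrak m$. We construct a homogeneous cocycle (4.1) with $f\notin J$.

For any $n$, the graded module $\mathfrak m^n(R/J)$ is non-zero. So it has a non-zero homogeneous element killed by $\theta$ and $\eta$. Represent this element by $f\in\mathfrak m^n$. By the Artin–Rees lemma, there are homogeneous $g_1,g_2\in\mathfrak m^{n-n_0}P_1$, with $n_0$ independent of $n$, such that
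$$\theta f=\partial g_1,\qquad \eta f=\partial g_2.$$
The only remaining condition for (4.1) to be a cocycle is
$$\partial g_3=\eta g_1-\theta g_2.\tag{4.2}$$

The right-hand side of (4.2), which we denote by $o$, is a $\partial$-cycle in $\mathfrak m^{n-n_0}P_1$. Choose $n_1\ge1$ such that
$$\partial P_2\cap\mathfrak m^{n_1}P_1\subset\partial(\mathfrak mP_2).$$
For $n$ large, the Artin–Rees lemma and Lemma 4.1 give a cycle $o'\in\mathfrak m^{n_1}P_1$ such that $o-\theta o'$ is a boundary lying in $\mathfrak m^{n_1}P_1$. We may take $o'$ homogeneous. After replacing $g_2$ by $g_2+o'$, equation (4.2) has a solution $g_3\in\mathfrak mP_2$.

Adjoining a generator which kills this cocycle enlarges $J$ strictly. Since $R$ is Noetherian, after finitely many steps $J$ contains a power of $\mathfrak m$. A morphism to $\mathbb C[u]$ vanishes on odd elements and on coboundaries. Hence it vanishes on $J$, and so on $a,b,v$.

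For $j=1$ we omit $w$, work over $\mathbb Q[a,b,v]$, and start with $J=0$. The cocycles have the form $f+sg_1$ with $\theta f=\partial g_1$, and there is no equation (4.2). Taking $n$ large at each step ensures that $f\in\mathfrak m^3$ and $g_1\in\mathfrak m^2P_1$. So all coefficients lie in $\mathcal B_1^{>4}$, and we conclude as before. $\square$

The generator $w$ is even, but Lemma 2.1 allows us to dispense with it.

**Proposition 4.3.** *There is an odd tower over the $k$-connected space $K_j=X_j/X_j^{(k)}$ whose pullback $E_j\to X_j$ has a total space with finite-dimensional rational cohomology.*

*Proof.* Apply Lemma 2.1 to the algebra $\mathcal A$ of Lemma 4.2. Consider the differentials of the odd generators of $\mathcal B_j\otimes_{\mathcal A}\mathcal A_\infty$, and set all odd generators equal to zero in them. The resulting polynomials generate a homogeneous ideal $I\subset\mathbb Q[a,b,v]$.

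A non-zero complex zero of $I$ would give a morphism
$$\mathcal B_j\otimes_{\mathcal A}\mathcal A_\infty\to\mathbb C[u]$$
which does not vanish on all of $a,b,v$. By Lemma 2.1(2), its restriction to $\mathcal B_j$ would extend to $\mathcal B_j\otimes_{\mathcal A}\mathcal D$. This contradicts Lemma 4.2.

So $I$ has finite codimension. It is already generated at some finite stage $\mathcal B_j\otimes_{\mathcal A}\mathcal A_n$. Filter this algebra by the sum of the degree and the number of odd factors. The associated graded complex is a Koszul complex on generators of $I$. Hence the cohomology is finite-dimensional.

The rational space with model $\mathcal A$ is $k$-connected, so the map to it from $X_j$ factors up to homotopy through $K_j$. We take the tower over $K_j$ which realizes $\mathcal A_n$. $\square$

We now turn to the groups.

**Lemma 4.4.** *Let $G$ be a $p$-group of order at most $p^5$ with cyclic centre $Z$. Then $A=G'Z$ is abelian. For one of the two pairs $(j,k)$, there are a surjection $\mathbb Z^k\to G/A$ and a $\mathbb Z^k$-equivariant embedding $A\to T$. Here $\mathbb Z^k$ acts on $T$ through its first $j$ coordinates.*

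*Proof.* Write $\gamma_i$ for the terms of the lower central series. We have $|G'|\le p^3$. If equality holds, then $G$ has two generators, $G'/\gamma_3$ is cyclic, and $G''=[G',\gamma_3]\subset\gamma_5=1$. So $G'$, and hence $A$, is abelian in all cases.

The coinvariants of the character group $\widehat A$ form the cyclic group $\widehat Z$. By Nakayama's lemma, $\widehat A$ is a cyclic $\mathbb Z[G/A]$-module. We identify it with a quotient ring of $\mathbb Z[G/A]$. The image $\mathfrak a$ of the augmentation ideal is nilpotent and has order $|A:Z|$. If $G$ is not abelian, then $G/A=(G/Z)^{\rm ab}$ is not cyclic. Thus always $|\mathfrak a|\le p^2$.

Suppose that $|\mathfrak a|\le p$. Choose generators $g_1,\dots,g_4$ of $G/A$ such that $g_2,g_3,g_4$ act trivially. Then $\widehat A$ is a quotient of $\mathbb Z[\nu]/(\nu^3)$, with $g_1=1+\nu$. We take $j=1$.

Suppose that $|\mathfrak a|=p^2$. Then $|Z|=p$, $A=G'$ and $G/A\cong(\mathbb Z/p)^2$. The subgroup $\gamma_3$ has order $p^2$, so it is not central. Hence $\mathfrak a^2\ne0$.

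Choose $g_1$ with $\nu=g_1-1\notin\mathfrak a^2$. Again $\widehat A$ is a quotient of $\mathbb Z[\nu]/(\nu^3)$. Take a second generator $g_2$. After multiplying it by a power of $g_1$, and then raising it to a power prime to $p$, it acts either as $1$ or as $1+\nu^2$. We take $j=1$ in the first case and $j=2$ in the second.

In each case the embedding $A\to T$ is dual to the surjection $\mathbb Z[\nu]/(\nu^3)\to\widehat A$. $\square$

**Theorem 4.5.** *There is a closed simply connected manifold on which, for every prime $p$, every $p$-group of order at most $p^5$ acts freely and smoothly.*

*Proof.* Such a group embeds in the product of its images under at most five irreducible complex representations. These images have cyclic centre. By taking a fifth power of the manifold, we may therefore restrict attention to groups with cyclic centre. It suffices to verify condition (3) of Theorem 3.2 for them when $p$ is large.

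With the notation of Lemma 4.4, put
$$\Gamma=G\times_{G/A}\mathbb Z^k,\qquad X'=X_j\times(S^1)^{k-j},\qquad E'=E_j\times(S^1)^{k-j}.$$

We claim that $BA\to BT$ extends to a map $B\Gamma\to X'$ over $B\mathbb Z^k$. Put $\pi=\pi_1T$. We have to extend an invariant class in $H^2(A;\pi)$ to $H^2(\Gamma;\pi)$. Since $H^1(A;\pi)=0$, the only obstruction is a torsion element of $H^3(\mathbb Z^k;\pi)$. For $k=2$ this group is zero. For $k=4$ it is torsion-free by the Künneth formula, because the invariants and the coinvariants of $1+\nu$ on $\pi$ are both $\mathbb Z$. This proves the claim.

Let $E\to B\Gamma$ be the pullback of $E'\to X'$. The fibre of $B\Gamma\to BG$ is a $k$-torus, and its map to $K_j$ is null-homotopic. Consequently the $G$-cover $Y$ of $E$ has the homotopy type of
$$F=(S^1)^k\times F_j,$$
where $F_j$ is the fibre of the tower in Proposition 4.3. This space depends only on $j$.

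On the other hand, the homotopy fibre of $E\to E'$ is the three-torus $T/A$, and the monodromy on its homology is unipotent.

Choose $d$ so that the rational homology of both $F$ and $E'$ vanishes above degree $d$. Both spaces have finite type. So for large $p$,
$$H_i(F;\mathbb Z_{(p)})=0=H_i(E';\mathbb F_p)\qquad(d<i\le d+5).$$
The Serre spectral sequence of $E\to E'$ now gives $H_{d+4}(E;\mathbb F_p)=0$.

Put $P=\tau_{\le d}C_*(Y;\mathbb Z_{(p)})$. Then
$$H_{d+4}\bigl(P\otimes^{\mathbf L}_{\mathbb Z_{(p)}G}\mathbb F_p\bigr)=H_{d+4}(E;\mathbb F_p)=0.$$
Thus the minimal free resolution of $P$ over the local ring $\mathbb Z_{(p)}G$ is zero in degree $d+4$. As $P$ has no homology above degree $d$, it is perfect. Lemma 2.2(1) gives a complex of projective $\mathbb ZG$-modules of length at most $d+1$ with homology $H_{\le d}(F;\mathbb Z)$. This verifies condition (3). $\square$

## 5. The obstruction in order $p^6$

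In this section we show that Theorem 4.5 is sharp. Let $p$ be odd, and let $G$ be the group of upper unitriangular $4\times4$ matrices over $\mathbb F_p$. In terms of matrix units, put
$$z=1+E_{14},\quad a_1=1+E_{24},\quad a_2=1+E_{13},\quad t_1=1+E_{12},\quad t_2=1-E_{34}.$$
The element $z$ is central, and $z,a_1,a_2\in G'$. Moreover $t_ia_it_i^{-1}=a_iz$, and $t_1,a_1$ commute with $t_2,a_2$.

We use normalized $\mathbb F_p$-cochains on the nerve $BG$. For $g\in G$ and an $n$-cochain $f$, write $h^g=g^{-1}hg$ and define
$$(\sigma_gf)(h_1,\dots,h_n)=f(h_1^g,\dots,h_n^g),$$
$$(\iota_gf)(h_1,\dots,h_{n-1})=\sum_{l=0}^{n-1}(-1)^lf(h_1,\dots,h_l,g,h_{l+1}^g,\dots,h_{n-1}^g).$$
The operator $\iota_g$ is the usual homotopy for conjugation. It satisfies
$$\delta\iota_g+\iota_g\delta=\sigma_g-1,\qquad \iota_g(ff')=(\iota_gf)(\sigma_gf')\pm f\,\iota_gf'.\tag{5.1}$$

For $g\notin\langle z\rangle$, let $L_g\cong S^1\times B\langle z\rangle$ consist of the simplices all of whose entries lie in $\langle z\rangle$, except possibly one, which lies in $g\langle z\rangle$. The class of a cocycle $f$ on $L_g$ is determined by the classes of $f$ and $\iota_gf$ on $\langle z\rangle$.

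Let $A_i=\langle a_i,z\rangle$. Let $S_i^n\subset BA_i$ be the product of the $n$-skeleton of $B\langle a_i\rangle$ with $B\langle z\rangle$. Put
$$L=L_{t_1}\cup L_{t_2}\cup S_1^2\cup S_2^2.$$
These four pieces meet pairwise in $B\langle z\rangle$, which is a retract of each. So a cohomology class on $L$ vanishes if it vanishes on every piece.

Call a cochain *admissible* if it vanishes on $L$ and its coboundary is a sum of products of two cochains vanishing on $L$.

**Lemma 5.1.** *Let $f$ be a cochain of degree $j$, where $3\le j\le2p-1$. If $\delta f$ is a sum of products of two admissible cochains, then $f|L$ is a coboundary.*

*Proof.* Fix $i$ and write $A=A_i$, $a=a_i$, $t=t_i$, $\sigma=\sigma_t$. Let $F^n$ consist of the cochains on $A$ which vanish on $S_i^{n-1}$. This filtration is multiplicative and $\sigma$-stable. We can write
$$H^*(A)=\Lambda(x,y)\otimes\mathbb F_p[X,Y],\qquad \sigma y=y+x,\quad\sigma Y=Y+X,$$
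where $x,X$ come from $\langle a\rangle$ and are fixed by $\sigma$. The induced filtration $F^nH^*(A)$ is by cohomological degree in $x,X$.

We need three facts.

(i) *If $\delta h\in F^{n+1}$, then $h$ is congruent to a cocycle modulo $F^n$.* Indeed, $H^*(S_i^n)$ and $H^*(A)$ have the same image in $H^*(S_i^{n-1})$.

(ii) *Let $n$ be odd. If $h\in F^1$, $\delta h\in F^3$, $h'\in F^n$ and $\delta h'\in F^{n+2}$, then $hh'$ and $h'h$ are coboundaries modulo $F^{n+2}$.* By (i) we may replace $h$ and $h'$ by cocycles. Then we use the fact that the product of two odd classes in $H^*(\langle a\rangle)$ is zero.

(iii) *A class of degree between $1$ and $2p-1$ which is $\sigma$-invariant modulo $F^3$ restricts to zero on $\langle z\rangle$.* Indeed, $(\sigma-1)Y^l$ has leading term $lXY^{l-1}$, and $(\sigma-1)(yY^l)$ has leading term $xY^l$. Neither can be cancelled by applying $\sigma-1$ to an element of $F^1$.

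For the rest of the proof, let $g$ be one of $t_{i'},a_{i'}$, where $i'\ne i$. It is central in $\langle A,t,g\rangle$. If $f'$ is admissible, then on $A$ we have $f'\in F^3$ and $\delta f'\in F^6$. The cochains $\iota_tf'$ and $\iota_gf'$ lie in $F^1$, and by (5.1) their coboundaries lie in $F^3$.

Consider first $h=(\iota_gf)|A$. We have $\delta h=-\iota_g\delta f\in F^4$. By (i), $h$ is congruent to a cocycle modulo $F^3$. Modulo coboundaries,
$$(\sigma-1)h\equiv-\iota_t\iota_g\delta f.$$
Expand the right-hand side by (5.1). Every term either has a factor in $F^3$ or is covered by (ii) with $n=1$. By (iii), the class of $\iota_gf$ on $\langle z\rangle$ is zero. Letting $i$ and $g$ vary, we obtain
$$[\iota_gf|\langle z\rangle]=0\qquad\text{for }g=t_1,t_2,a_1,a_2.\tag{5.2}$$

Next, $\delta f\in F^6$ on $A$, so $f|A$ is congruent modulo $F^5$ to a cocycle $f_0$. Modulo coboundaries, $(\sigma-1)f\equiv\iota_t\delta f$. By (ii) with $n=3$, the class $[f_0]$ is $\sigma$-invariant modulo $F^5$.

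By (iii), $[f_0]\in F^1$. Then (5.2) for $g=a$ gives $[f_0]\in F^2$. The component of $[f_0]$ of filtration two is a multiple of $XY^{l-1}$ if $j=2l$, and of $XyY^{l-1}$ if $j=2l+1$.

In the even case, $\sigma-1$ maps $F^3H^{2l}(A)$ into $F^5$, while
$$(\sigma-1)(XY^{l-1})\equiv(l-1)X^2Y^{l-2}\pmod{F^5},\qquad 2\le l<p.$$
In the odd case, $\sigma-1$ maps $F^3H^{2l+1}(A)$ into $F^4$, while
$$(\sigma-1)(XyY^{l-1})\equiv xXY^{l-1}\pmod{F^4}.$$
In both cases the component must vanish. Hence $f$ is a coboundary on $S_i^2$. Together with (5.2), this proves the lemma. $\square$

**Proposition 5.2.** *Let $C$ be a complex of finitely generated projective $\mathbb Z_{(p)}G$-modules in degrees $0,\dots,c$. Suppose that $H_*(C)$ is non-zero and free over $\mathbb Z_{(p)}$, and that $G$ acts trivially on it. Then $c\ge2p-1$.*

*Proof.* Homological perturbation [6] transfers the action to a twisting cochain
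$$\varphi=\sum_{j=2}^{c+1}\varphi_j,\qquad \delta\varphi+\varphi\varphi=0.$$
Here $\varphi_j$ is a $j$-cochain on $G$ whose values are endomorphisms of $H_*(C)$ raising degree by $j-1$. There is no term $\varphi_1$, because the action on homology is trivial.

Reduce modulo $p$. For every subgroup $S$, the tensor product $C_*(BS)\otimes H_*(C/p)$, twisted by $\varphi$, computes the hyperhomology $H_*(S;C/p)$.

Suppose that $c\le2p-2$. We show, by induction on $j$, that a gauge transformation makes $\varphi_2,\dots,\varphi_j$ vanish on $L$. A gauge transformation $1+\psi$, where $\psi$ is a $(j-1)$-cochain of total degree zero, changes $\varphi_j$ by $\pm\delta\psi$ and leaves the lower terms unchanged. So it suffices to prove that $\varphi_j|L$ is a coboundary.

The class of $\varphi_2$ lifts to $\mathbb Z_{(p)}$, and is therefore inflated from $G/G'$. Each of the four pieces of $L$ maps to $B(G/G')$ through a circle or a point. This settles the case $j=2$. For $j\ge3$, the matrix entries of the lower terms are admissible by induction. Lemma 5.1 then applies to each entry of $\varphi_j$.

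We may thus assume that $\varphi$ vanishes on $\langle z\rangle$. It follows that
$$H_*(\langle z\rangle;C/p)\cong H_*(\langle z\rangle;\mathbb F_p)\otimes H_*(C/p),$$
which is non-zero in infinitely many degrees. This is impossible for a bounded complex of projective modules. $\square$

**Theorem 5.3.** *The family $\mathcal P_r$ is realizable if and only if $r\le5$.*

*Proof.* Theorem 4.5 covers $r\le5$.

Suppose that $\mathcal P_r$ is realizable for some $r\ge6$. Then so is the family of the above groups $G$, since $G\times(\mathbb Z/p)^{r-6}$ has order $p^r$. Take complexes as in Theorem 3.2(3). For large $p$ their homology has no $p$-torsion. The action on rational homology is then also trivial, because $GL_b(\mathbb Q)$ has no element of order $p$ when $p>b+1$. Since the lengths are bounded, this contradicts Proposition 5.2. $\square$

*Remark.* For an arbitrary family, the proof of Theorem 3.2 shows that its three conditions remain equivalent when each is required only for the members of order prime to a suitable integer. We do not know whether condition (3) implies realizability for an infinite family of $p$-groups with $p$ fixed.
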